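\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\ka}{\mathcal{A}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Def}{{\rm Def}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\td}{{\rm td}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\id}{{\rm id}}
\newcommand{\Or}{{\rm O}}
\renewcommand{\cong}{\simeq}

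\begin{document}

\title[Derived equivalences and Hodge isometries]{Derived equivalences and Hodge isometries of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every rational Hodge isometry between projective hyperk\"ahler manifolds of O'Grady's ten-dimensional type is algebraic. This is deduced from a theorem valid for any deformation type with $b_2\geq5$: if each projective member has one twisted Fourier--Mukai partner with a kernel of non-zero rank, then all rational Hodge isometries between projective members are algebraic. Nothing has to be known about the kernel apart from its rank being non-zero.
\end{abstract}

\maketitle

The second cohomology of a projective hyperk\"ahler manifold $Z$ carries a Hodge structure and a quadratic form, and a recurring problem is to realise isometries between such structures geometrically. For the Fano variety of lines $F_X$ of a cubic fourfold $X$, Bottini and Huybrechts \cite{BH} found a Hodge isometry between the Mukai lattices of $F_X$ and of the Hilbert square of the Kuznetsov component $\ka_X$. Using twisted Poincar\'e sheaves, they constructed the derived equivalence predicted by Galkin for generic $F_X$ with a rational Lagrangian fibration. Kemboi and Segal \cite{KS} have since constructed it for all $X$, and Guo and Zhang \cite{GZ} have lifted all orientation preserving Hodge isometries between Mukai lattices of Kuznetsov components to equivalences.\smallskip

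These results concern integral isometries. Rational ones are far more numerous, and for them one asks for algebraic cycles. The following case of the Hodge conjecture goes back, for K3 surfaces, to a question of {\v S}afarevi{\v c}.

\begin{conj}\label{conj}
Let $Z$ and $Z'$ be deformation equivalent projective hyperk\"ahler manifolds. Then every Hodge isometry $H^2(Z,\QQ)\cong H^2(Z',\QQ)$ is induced by an algebraic cycle on $Z\times Z'$.
\end{conj}

After partial results of Mukai and Nikulin, the case of K3 surfaces was settled by Buskin \cite{Bu}, and Huybrechts \cite{HuyIso} gave a second proof by means of twisted derived categories. Markman \cite{MaIso} proved the conjecture for ${\rm K3}^{[n]}$-type; see also Maulik, Shen, and Yin \cite{MSY} for motivic refinements. For generalised Kummer type it is a result of Varesco \cite{Va}, which rests on the algebraicity of the Kuga--Satake correspondence due to Voisin. Each of these proofs depends on the geometry of the deformation type at hand.

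\subsection{The conjecture for O'Grady's tenfolds}
Our main result concerns the deformation type OG10. It contains the resolutions of O'Grady's singular moduli spaces of sheaves on K3 surfaces and the intermediate Jacobian fibrations of cubic fourfolds. A very general polarised member is of neither kind.

\begin{thm}\label{thm1}
Conjecture \ref{conj} holds for all projective hyperk\"ahler manifolds of {\rm OG10}-type.
\end{thm}

It follows from a statement about arbitrary deformation types. Consider the following condition on a projective hyperk\"ahler manifold $Z$.
\begin{itemize}
\item[$(\ast)$] There exist a projective hyperk\"ahler manifold $Y$, Brauer classes $\alpha$ on $Z$ and $\beta$ on $Y$, and a Fourier--Mukai equivalence $\Db(Z,\alpha)\cong\Db(Y,\beta)$ whose kernel has non-zero rank.
\end{itemize}

\begin{thm}\label{thm2}
Fix a deformation type of hyperk\"ahler manifolds with $b_2\geq5$, and assume that all its projective members satisfy $(\ast)$. Then Conjecture \ref{conj} holds for this deformation type. More precisely, the class in $H^2(Z,\QQ)\otimes H^2(Z',\QQ)$ of any rational Hodge isometry is the class of a $\QQ$-cycle of codimension two.
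\end{thm}

Hartlieb and Shah \cite[Cor.\ 5.9]{HS} show that for every hyperk\"ahler manifold $Z$ of ${\rm K3}^{[n]}$- or OG10-type there are a manifold $Y$ of the same type and a twisted vector bundle on $Z\times Y$ that induces a twisted derived equivalence. They use transverse Lagrangian fibrations, cf.\ also Kapustka and Kapustka \cite{KK}. In their construction $H^2(Z,\QQ)$ and $H^2(Y,\QQ)$ are Hodge isometric, so $Y$ is projective whenever $Z$ is. Hence $(\ast)$ holds for OG10-type, and Theorem \ref{thm2} implies Theorem \ref{thm1}.\smallskip

A single kernel only accounts for a single isometry, and the content of Theorem \ref{thm2} is the passage from this one to all others. Buskin and Markman obtain enough isometries by constructing an infinite series of stable bundles and deforming them along twistor lines. We instead conjugate the tensor product with a line bundle on $Y$ by the given equivalence. The resulting kernel on $Z\times Z$ turns out to deform along the graph of a reflection of the period domain, and every reflection in a vector of negative square arises in this way. This step uses neither stability nor twistor lines. On a K3 surface, $(\ast)$ is satisfied by the ideal sheaf of the diagonal, so one also obtains another proof of Buskin's theorem.\smallskip

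We do not prove $(\ast)$ for an arbitrary deformation type. In particular, Conjecture \ref{conj} is not settled here in general, and among the known types the six-dimensional one of O'Grady is not covered.

\subsection{Consequences for Hodge classes}
Write $T(Z)\subset H^2(Z,\QQ)$ for the rational transcendental lattice. Its algebra of Hodge endomorphisms is a totally real field or a CM field \cite{Za}.

\begin{cor}\label{cor1}
Let $Z$ be a projective hyperk\"ahler manifold of {\rm OG10}-type for which the endomorphism field of $T(Z)$ is a CM field. Then all Hodge classes in $H^2(Z,\QQ)^{\otimes k}\subset H^{2k}(Z^k,\QQ)$ are algebraic for all $k$. In particular, the Hodge conjecture holds for $H^4(Z,\QQ)$.
\end{cor}

\begin{cor}\label{cor2}
Let $Z$ be a projective hyperk\"ahler manifold of {\rm OG10}-type, and let $W$ be a projective K3 surface or the Fano variety of lines of a smooth cubic fourfold. Then every Hodge isometry $T(W)\cong T(Z)$ is induced by an algebraic cycle on $W\times Z$.
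\end{cor}

Several ideas used below are due to others. Decomposing an isometry into reflections and working with the normalised Chern character are taken from \cite{Bu,HuyIso,MaIso}. That the obstruction to deforming a Fourier--Mukai kernel can be absorbed by deforming its target goes back to Toda \cite{To}; it was combined with algebraisation by Addington and Thomas \cite{AT} and by Lieblich and Olsson \cite{LO}. The shape of our autoequivalences is suggested by the extended Mukai lattice of Taelman \cite{Ta} and Beckmann \cite{Be}, although their theory is not used. Ergodic methods were introduced into the subject by Verbitsky \cite{VeErg}.

\subsection{Conventions and background}\label{sec:conv}
We work over $\CC$, and cycles have rational coefficients. The Beauville--Bogomolov form is denoted by $q$ or $(\ ,\ )$. A vector $v$ is called positive or negative according to the sign of $q(v)$, and $s_v(x)=x-2(x,v)v/q(v)$ is the associated reflection. The base $\Def(Z)$ of the universal deformation is smooth, and the period map identifies it with a germ of the quadric $\{q=0\}\subset\PP(H^2(Z,\CC))$. See \cite{HuyInv,MaSur} for these and other basic facts.\smallskip

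Using $q$ on the first factor, a linear map $g\colon H^2(Z,\QQ)\to H^2(Z',\QQ)$ corresponds to a class
$$[g]\in H^2(Z,\QQ)\otimes H^2(Z',\QQ)\subset H^4(Z\times Z',\QQ).$$
For projective $Z$ and $Z'$, we call $g$ \emph{algebraic} if $[g]$ is the class of a cycle. The $(2,2)$-K\"unneth component of any cycle class in $H^4(Z\times Z',\QQ)$ is algebraic, for the only other components are pull-backs of its restrictions to $Z\times{\rm pt}$ and ${\rm pt}\times Z'$.

\begin{lem}\label{lem:comp}
An algebraic Hodge isometry $g$ is induced by a correspondence in the usual sense. Inverses and compositions of algebraic Hodge isometries are algebraic. A Hodge isometry that agrees with $g$ on $T(Z)$ is algebraic as well.
\end{lem}

\begin{proof}
Let $h$ be ample on $Z$ and $\dim Z=2n$. By the Fujiki relation, there is a $c>0$ with $\int h^{2n-2}xy=c\,(x,y)$ for all $x\in T(Z)$ and $y\in H^2(Z,\QQ)$. So the correspondence $c^{-1}h^{2n-2}\cdot[g]$ acts as $g$ on $T(Z)$. Its action on $\NS(Z)_\QQ$ is corrected by adding products of curves in $Z$ and divisors in $Z'$. This proves the first assertion. The others follow, as $[g^{-1}]$ is the transpose of $[g]$, as $[g'g]=(\id\otimes g')[g]$, and as all classes in $\NS(Z)_\QQ\otimes\NS(Z')_\QQ$ are algebraic.
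\end{proof}

We represent Brauer classes by $\mu_m$-gerbes and view twisted perfect complexes as perfect complexes on these gerbes. They then have Chern characters in rational cohomology. A $\mu_m$-gerbe extends uniquely over any infinitesimal thickening. For a twisted complex $P$ of rank $r\ne0$ we set
$$\kappa(P)=\ch(P)\cdot\exp(-c_1(P)/r).$$
If $P$ lives on a product $Z\times Y$ of hyperk\"ahler manifolds, we let
$$\gamma(P)\colon H^2(Z,\QQ)\to H^2(Y,\QQ)$$
be the map for which $[\gamma(P)]$ is the $(2,2)$-K\"unneth component of $\kappa(P)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Kernels of non-zero rank}\label{sec:kernels}

In this section, $Z$ and $Y$ are projective hyperk\"ahler manifolds of dimension $2n$, and $P$ is the kernel of an equivalence $\Db(Z,\alpha)\cong\Db(Y,\beta)$ with $r=\rk(P)\ne0$. We show that $P$ deforms formally along with every deformation of $Z$, and deduce that $\gamma(P)$ is a similitude.\smallskip

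After a shift we may assume $r>0$. Some power $\det(P)^{\otimes m}$ descends to a line bundle on $Z\times Y$, which is of the form $N_1\boxtimes N_2$. Multiply the two gerbes by the gerbes of $mr$-th roots of $N_1$ and $N_2$, and tensor $P$ with the inverses of the tautological roots. This affects neither the two categories, nor $\Ext^\ast(P,P)$, nor $\kappa(P)$. We may therefore assume that $P$ is \emph{normalised}, i.e.\ that a power of $\det(P)$ is trivial. In this case, $\kappa(P)=\ch(P)$.\smallskip

A suitable tensor power $P^{\otimes N}$ descends to an untwisted perfect complex on $Z\times Y$, with Chern character $\kappa(P)^N$. Since $r\neq0$, the components of $\kappa(P)$ are polynomials with rational coefficients in those of $\kappa(P)^N$.

\subsection{Obstructions}
We use the standard obstruction theory for perfect complexes, see \cite{Li,HT}, and \cite{HP} for the twisted setting. Let $A'\to A$ be a surjection of local Artinian $\CC$-algebras whose kernel $I$ is annihilated by the maximal ideal. Suppose we are given a deformation of $Z\times Y$ over $A'$ and a deformation $P_A$ of $P$ over its restriction to $A$. Then there is a class
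$$o\in\Ext^2(P,P)\otimes I$$
which vanishes if and only if $P_A$ lifts to $A'$. Its trace is the obstruction to lifting $\det(P_A)$. Changing the deformation over $A'$ by $\xi\in H^1(T_{Z\times Y})\otimes I$ changes $o$ by $\delta(\xi)$, where the linear map $\delta$ is, up to sign, the contraction with the Atiyah class of $P$.\smallskip

As $H^1(\ko_{Z\times Y})=0$ and $P$ is normalised, a power of $\det(P_A)$ is trivial. Hence $o$ and the image of $\delta$ are contained in the trace-free part, which we indicate by a subscript $0$.

\begin{lem}\label{lem:delta}
The map $\delta\colon H^1(Y,T_Y)\to\Ext^2(P,P)_0$ is bijective. The same holds for $H^1(Z,T_Z)$, so that $b_2(Z)=b_2(Y)$.
\end{lem}

\begin{proof}
Convolution with $P$ is an equivalence from $\Db(Y\times Y,\beta^{-1}\boxtimes\beta)$ to $\Db(Z\times Y,\alpha^{-1}\boxtimes\beta)$ and sends the twisted sheaf $\ko_\Delta$ to $P$. The local Ext sheaves of $\ko_\Delta$ are the $\bigwedge^jT_Y$. Therefore,
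$$\dim\Ext^2(P,P)\leq h^2(\ko_Y)+h^1(T_Y)+h^0({\textstyle\bigwedge^2}T_Y)=h^1(T_Y)+2.$$
Since $r\neq 0$, the trace maps $\Ext^2(P,P)$ onto the two-dimensional space $H^2(\ko_{Z\times Y})$. Thus $\dim\Ext^2(P,P)_0\leq h^1(T_Y)$, and it suffices to prove injectivity.\smallskip

Let $Y_\xi$ be the first order deformation given by $\xi\in H^1(T_Y)$, and assume $\delta(\xi)=0$. Then $P$ lifts to $Z\times Y_\xi$. Convolving the lift with the inverse kernel of $P$ gives a twisted perfect complex on $Y\times Y_\xi$ that lifts $\ko_\Delta$. Such a complex is a sheaf, flat over $\CC[\varepsilon]$, and by Nakayama's lemma it is \'etale locally generated by one element. So its scheme-theoretic support is a flat deformation of the diagonal. It is thus the graph of an isomorphism between the trivial deformation and $Y_\xi$, whence $\xi=0$. The argument for $Z$ is symmetric.
\end{proof}

Let $(R,\mathfrak m)$ be the completed local ring of $\Def(Z)$.

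\begin{prop}\label{prop:formal}
There is a morphism $\tau$ from the formal completion of $\Def(Z)$ to that of $\Def(Y)$ such that $P$ admits compatible lifts over all $R/\mathfrak m^k$ to the product of the universal deformation of $Z$ and the pull-back under $\tau$ of the universal deformation of $Y$.
\end{prop}

\begin{proof}
Assume $\tau$ and the lift of $P$ have been constructed over $R/\mathfrak m^k$, and let $I=\mathfrak m^k/\mathfrak m^{k+1}$. Since $\Def(Y)$ is smooth, $\tau$ can be extended to $R/\mathfrak m^{k+1}$. The resulting obstruction lies in $\Ext^2(P,P)_0\otimes I$. By Lemma \ref{lem:delta}, it vanishes after modifying the extension by an element of $H^1(T_Y)\otimes I$.
\end{proof}

\subsection{The similitude attached to a kernel}
Let $\sigma_Z$ be the symplectic form of $Z$.

\begin{lem}\label{lem:nonzero}
One has $\gamma(P)(\sigma_Z)\ne0$.
\end{lem}

\begin{proof}
We have to show that the component of $\ch_2(P)$ in $H^{0,2}(Z)\otimes H^{2,0}(Y)$ is non-zero. By complex conjugation, we may instead consider the component in $H^0(Z,\Omega_Z^2)\otimes H^2(Y,\ko_Y)$. The class $\ch_2(P)$ is a non-zero multiple of the trace of the square of the Atiyah class. So, up to a non-zero factor, this component is Mukai's two-form, whose value at $z\in Z$ is
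$${\textstyle\bigwedge^2}T_zZ\to{\textstyle\bigwedge^2}\Ext^1(P_z,P_z)\to\Ext^2(P_z,P_z)\xrightarrow{\ \tr\ }H^2(Y,\ko_Y),$$
cf.\ \cite{KM}. Here the first arrow is induced by the Kodaira--Spencer map and the second is the Yoneda product. Now $P_z$ is the image of the skyscraper sheaf at $z$ under an equivalence, so the composition of the first two arrows is bijective. The trace is surjective, because $P_z$ has rank $r\ne0$.
\end{proof}

\begin{prop}\label{prop:sim}
The map $\gamma=\gamma(P)$ is an isomorphism of rational Hodge structures, and $q_Y\circ\gamma=c\cdot q_Z$ for some $c>0$. The morphism $\tau$ is the completion of the isomorphism $\Def(Z)\cong\Def(Y)$, $t\mapsto\gamma(t)$, induced by $\gamma$ on periods. Moreover, $\kappa(P)$ is a Hodge class on $Z_t\times Y_{\gamma(t)}$ for all $t\in\Def(Z)$.
\end{prop}

\begin{proof}
The Chern character of a perfect complex on an infinitesimal deformation is horizontal, and its $i$-th component lies in the step $F^i$ of the Hodge filtration, see \cite{Bl} or \cite[\S\,5]{BF}. Apply this to the $N$-th tensor powers of the lifts in Proposition \ref{prop:formal}. It shows that the formal graph of $\tau$ is contained in the Hodge locus of $\kappa(P)$ in $\Def(Z)\times\Def(Y)$.\smallskip

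In particular, along this graph $\gamma$ maps the period line of $Z$ into the one of $Y$. Hence $q_Y\circ\gamma$ vanishes on the formal neighbourhood of a point of the smooth irreducible quadric $\{q_Z=0\}$, and so $q_Y\circ\gamma=c\cdot q_Z$. Evaluating on $\sigma_Z+\bar\sigma_Z$ and using Lemma \ref{lem:nonzero} gives $c>0$. Thus $\gamma$ is injective, and bijective by Lemma \ref{lem:delta}. The description of $\tau$ now follows from the local Torelli theorem. Finally, the Hodge locus is an analytic subspace containing the completion of the smooth germ $\{(t,\gamma(t))\}$, and so it contains the germ itself.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Realising reflections}\label{sec:refl}

We have no control over the similitude $\gamma(P)$ provided by $(\ast)$. The purpose of this section is to trade $P$ for kernels on $Z\times Z$ with a prescribed similitude, and to turn their formal deformations into algebraic cycles. Throughout, $Z$ is a projective hyperk\"ahler manifold of dimension $2n$ with $b_2(Z)\geq5$ that satisfies $(\ast)$.

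\subsection{Conjugating line bundles}

\begin{prop}\label{prop:refl}
For every $v\in\NS(Z)_\QQ$ with $q(v)\neq0$ there is an autoequivalence of $\Db(Z,\alpha)$ with a kernel $K$ of non-zero rank such that
$$\gamma(K)\in\QQ^\ast\cdot s_v.$$
\end{prop}

\begin{proof}
Let $\Phi\colon\Db(Z,\alpha)\cong\Db(Y,\beta)$ be as in $(\ast)$, with normalised kernel $P$ of rank $r$. By Proposition \ref{prop:sim}, the map $\theta=\gamma(P)/r$ is a Hodge similitude. So there is a line bundle $M$ on $Y$ whose class $\mu$ is a non-zero multiple of $\theta(v)$, and $q(\mu)\ne0$.\smallskip

Up to an even shift, the kernel of $\Phi^{-1}\circ(\ \otimes M^k)\circ\Phi$ is
$$K_k=Rp_{13\ast}\bigl(p_{12}^\ast P\otimes p_2^\ast M^k\otimes p_{32}^\ast P^\vee\bigr),$$
where the $p$'s are the projections from $Z\times Y\times Z$. The complex in brackets is twisted by a gerbe pulled back from $Z\times Z$, and the Grothendieck--Riemann--Roch formula reads
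\begin{equation}\label{eqn:GRR}
\ch(K_k)=p_{13\ast}\bigl(p_{12}^\ast\ch(P)\cdot p_{32}^\ast\ch(P^\vee)\cdot p_2^\ast(e^{k\mu}\,\td(Y))\bigr).
\end{equation}
(To reduce to the untwisted formula, pull back to a Brauer--Severi variety over $Z\times Z$, which is injective on rational cohomology.) We claim that $K=K_k$ has the required properties for $k\gg0$.\smallskip

\emph{Step 1: The limit.} By the Fujiki relation, the polynomial $F(y)=\int_Yy^{2n}/(2n)!$ on $H^2(Y,\QQ)$ is a positive multiple of $q(y)^n$. In particular, $F(\mu)\ne0$. Since $c_1(P)=0$, the only K\"unneth components of $\ch(P)$ of degree at most two on both factors are $r$ and $r[\theta]$, and the same is true for $\ch(P^\vee)$. We regard the components $\ch^{i,j}\in H^i(Z)\otimes H^j(Z)$ of $\ch(K_k)$ with $i,j\in\{0,2\}$ as multilinear forms on $H^2(Z,\QQ)$ via $q$. Then (\ref{eqn:GRR}) gives
\begin{align*}
\rk(K_k)&=r^2k^{2n}F(\mu)+O(k^{2n-1}),\\
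\ch^{2,0}(x)&=r^2k^{2n-1}\,dF_\mu(\theta x)+O(k^{2n-2}),\\
\ch^{0,2}(x')&=r^2k^{2n-1}\,dF_\mu(\theta x')+O(k^{2n-2}),\\
\ch^{2,2}(x,x')&=r^2k^{2n-2}\,d^2F_\mu(\theta x,\theta x')+O(k^{2n-3}).
\end{align*}
So $\rk(K_k)\neq0$ for $k\gg0$. The $(2,2)$-component of $\kappa(K_k)$ is $\ch^{2,2}-\ch^{2,0}\ch^{0,2}/\rk(K_k)$, and therefore
$$\lim_{k\to\infty}k^{2-2n}\,(\gamma(K_k)x,x')=r^2F(\mu)\cdot d^2(\log|F|)_\mu(\theta x,\theta x').$$
The Hessian on the right is
$$d^2(\log|F|)_\mu(y,y')=\frac{2n}{q(\mu)}\Bigl((y,y')-2\frac{(y,\mu)(y',\mu)}{q(\mu)}\Bigr)=\frac{2n}{q(\mu)}\,(s_\mu y,y').$$
As $\theta$ is a similitude that maps $\QQ v$ to $\QQ\mu$, we conclude that $k^{2-2n}\gamma(K_k)$ converges to a non-zero multiple of $s_v$. In particular, $\gamma(K_k)$ is not a scalar for $k\gg0$.\smallskip

\emph{Step 2: Exactness.} Fix such a $k$, and let $t\in\Def(Z)$ be orthogonal to $v$. Then $\mu$ is of type $(1,1)$ on $Y_{\theta(t)}$. By Proposition \ref{prop:sim}, the classes $\ch(P)$ and $\ch(P^\vee)$ are Hodge classes on $Z_t\times Y_{\theta(t)}$. Hence (\ref{eqn:GRR}) is a Hodge class on $Z_t\times Z_t$, and the period of $Z_t$ is an eigenvector of $\gamma(K_k)$.\smallskip

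These periods fill an open subset of the irreducible quadric in $\PP(v^\perp_\CC)$. This quadric must then lie in one of the finitely many eigenspaces, and so $\gamma(K_k)$ acts on $v^\perp$ as a scalar $a\in\QQ$. On the other hand, $K_k$ is the kernel of an equivalence and has non-zero rank, so $\gamma(K_k)$ is a similitude by Proposition \ref{prop:sim}. Thus $a\ne0$ and $\gamma(K_k)(v)=\pm av$. Step 1 excludes the plus sign.
\end{proof}

\begin{remark}
On $Z$ itself the reflection $s_v$ is of no interest, for it is the identity on $T(Z)$. The point is that, by Proposition \ref{prop:sim}, the kernel $K$ deforms formally to $Z_t\times Z_{s_v(t)}$. Once $v$ ceases to be of type $(1,1)$, the two factors are in general no longer birational.
\end{remark}

\subsection{Algebraisation}
For a class $h\in\NS(Z)_\QQ$, let $\Def(Z,h)\subset\Def(Z)$ be the hypersurface along which $h$ stays of type $(1,1)$.

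\begin{prop}\label{prop:local}
Let $v\in\NS(Z)_\QQ$ with $q(v)\ne0$, and assume that $h$ and $s_v(h)$ are both ample. Then
$$s_v\colon H^2(Z_t,\QQ)\to H^2(Z_{s_v(t)},\QQ)$$
is algebraic for all $t$ in a neighbourhood of the origin in $\Def(Z,h)$.
\end{prop}

\begin{proof}
Normalise the kernel $K$ of Proposition \ref{prop:refl}, and let $R_h$ be the completed local ring of $\Def(Z,h)$. By Propositions \ref{prop:formal} and \ref{prop:sim}, $K$ lifts to the product of the two formal families over $R_h$ obtained by completing $t\mapsto Z_t$ and $t\mapsto Z_{s_v(t)}$. Multiples of $h$ and $s_v(h)$, respectively, extend to relatively ample line bundles on these families. So they are the completions of smooth projective $R_h$-schemes $\mathcal Z$ and $\mathcal Z'$. By Grothendieck's existence theorem for perfect complexes \cite[\S\,3.6]{Li}, the lifts of the untwisted complex $K^{\otimes N}$ come from a perfect complex $G$ on $\mathcal Z\times_{R_h}\mathcal Z'$.\smallskip

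The two polarised families and $G$ are defined over a finitely generated subalgebra $A\subset R_h$, over which we may assume the families to be smooth. Let $u_0\in{\rm Spec}(A)$ be the image of the closed point, and let $U$ be a small contractible analytic neighbourhood of $u_0$. For $u\in U$, the $(2,2)$-component of $\ch_2(G_u)$ is algebraic. It is the parallel transport of the $(2,2)$-component of
$$\ch_2(K^{\otimes N})=N\,\rk(K)^{N-1}\ch_2(K),$$
which is a non-zero multiple of $[s_v]$. Hence $s_v\colon H^2(\mathcal Z_u,\QQ)\to H^2(\mathcal Z'_u,\QQ)$ is algebraic. In particular, if $\varphi\colon U\to\Def(Z,h)$ is the classifying map of the first family, then $s_v\circ\varphi$ is the classifying map of the second.\smallskip

The inclusion $A\subset R_h$ defines a formal section of $\varphi$ through $u_0$. By Artin's approximation theorem \cite{Ar}, there is also an analytic section. So the image of $\varphi$ contains a neighbourhood of the origin.
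\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Arbitrary isometries}

We now prove Theorem \ref{thm2} and the two corollaries. Every isometry is a product of reflections, but Proposition \ref{prop:local} only applies to those that keep a given polarisation ample. We first deal with isometries that fix the polarisation, and then move the polarisation by an ergodicity argument.

\subsection{Good pairs}
Fix a deformation type as in Theorem \ref{thm2}. Let $\Lambda$ be its lattice and $V=\Lambda\otimes\QQ$, which has signature $(3,b-3)$ with $b\geq5$. Let $\MM$ be a connected component of the moduli space of marked manifolds $(Z,\eta)$, and let $D\subset\PP(V_\CC)$ be the period domain. We need the following facts from \cite{HuyInv,VeTor}, see also the survey \cite{MaSur}.
\begin{enumerate}
\item[(i)] The period map $\MM\to D$ is surjective. If $t^\perp\cap V$ is spanned by one positive vector, then the fibre over $t$ is a single point, and the corresponding manifold is projective. We call such a period $t$ \emph{generic}.
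\item[(ii)] The real and imaginary parts of the symplectic form together with a K\"ahler class orient the positive three-spaces in $V_\RR$, and this orientation is constant on $\MM$.
\item[(iii)] The stabiliser $\Gamma\subset\Or(\Lambda)$ of $\MM$ has finite index. It is contained in the group $\Or^+(V)$ of rational isometries that preserve the orientation.
\end{enumerate}

For a positive $h\in V$, let $D_h$ be the set of all $t\in D\cap h^\perp$ for which $({\rm Re}\,t,{\rm Im}\,t,h)$ is positively oriented. It is a connected manifold, and $g(D_h)=D_{g(h)}$ for $g\in\Or^+(V)$. The generic periods in $D_h$ form the complement of countably many hypersurfaces, which is dense and connected. On the manifold with such a period, $h$ is ample.\smallskip

Let $h\in V$ be positive and $g\in\Or^+(V)$. A \emph{realisation} of $(h,g)$ at $t\in D_h$ is a pair $(Z,\eta),(Z',\eta')\in\MM$ with periods $t$ and $g(t)$ such that $\eta^{-1}(h)$ and $\eta'^{-1}(g(h))$ are ample. We call it algebraic if $\eta'^{-1}g\eta$ is algebraic. At a generic $t$ there is exactly one realisation. The pair $(h,g)$ is called \emph{good} if its realisations at all generic $t\in D_h$ are algebraic.

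\begin{lem}\label{lem:spread}
Assume that the realisations of $(h,g)$ at all generic periods in some non-empty open subset of $D_h$ are algebraic. Then every realisation of $(h,g)$ is algebraic. In particular, $(h,g)$ is good.
\end{lem}

\begin{proof}
A realisation at $t$ extends to a pair of smooth projective families of realisations over a connected open neighbourhood $U\subset D_h$ of $t$. So the set $D'\subset D_h$ of periods admitting a realisation is open. It contains all generic periods and is therefore connected.\smallskip

The relative Hilbert scheme of the fibre product of the two families has countably many components, each proper over $U$. Hence the locus in $U$ where the flat class $[g]$ is algebraic is a countable union of closed analytic subsets. By Baire's theorem, it is all of $U$ as soon as it contains the generic periods of a non-empty open subset of $U$.\smallskip

Consequently, the set of points of $D'$ near which all realisations at generic periods are algebraic is both open and closed. By assumption it is not empty, so it equals $D'$. The previous paragraph, applied to the families through an arbitrary realisation, proves the claim.
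\end{proof}

Isometries preserve genericity of periods. Thus, by Lemma \ref{lem:comp}, good pairs form a groupoid: if $(h,g)$ and $(g(h),g')$ are good, then so are $(h,g'g)$ and $(g(h),g^{-1})$.

\begin{lem}\label{lem:open}
Let $h\in V$ be positive. There is an open set $\Omega_h\subset\PP(V_\RR)$ of negative lines such that:
\begin{enumerate}
\item[{\rm(a)}] $\Omega_h$ contains every negative line in $h^\perp_\RR$ that is not defined over $\QQ$;
\item[{\rm(b)}] $(h,s_v)$ is good for every $v\in V$ with $\RR v\in\Omega_h$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\RR\ell\subset h^\perp_\RR$ be an irrational negative line. It suffices to show that $(h,s_v)$ is good for all $v\in V$ with $\RR v$ close to $\RR\ell$. Note that reflections in negative vectors belong to $\Or^+(V)$.\smallskip

The space $\langle h,\ell\rangle^\perp$ has signature $(2,b-4)$. So $D_h\cap\ell^\perp$ is a non-empty open subset of a smooth quadric of positive dimension that spans $\langle h,\ell\rangle^\perp_\CC$. Since $\RR\ell$ is irrational, $\langle h,\ell\rangle_\RR\cap V=\QQ h$. Hence, for every $w\in V\setminus\QQ h$, the hyperplane $w^\perp$ meets $D_h\cap\ell^\perp$ in a nowhere dense set. It follows that $D_h\cap\ell^\perp$ contains a generic period $t_\ast$.\smallskip

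Let $Z_\ast$ be the corresponding marked manifold, on which $h$ is a K\"ahler class. The K\"ahler condition is open in families. So, on all small deformations of $Z_\ast$, every real $(1,1)$-class in a fixed neighbourhood of $h$ is K\"ahler.\smallskip

Now let $\RR v$ be a rational line close to $\RR\ell$. Projecting the positive plane defined by $t_\ast$ to $\langle h,v\rangle^\perp$ gives a period $t_0\in D_h\cap v^\perp$ close to $t_\ast$. Also, $s_v(h)$ is close to $s_\ell(h)=h$. On the small deformation $Z$ of $Z_\ast$ with period $t_0$, the classes $h$ and $v$ are therefore algebraic, and $h$ and $s_v(h)$ are ample. As $Z$ satisfies $(\ast)$, Proposition \ref{prop:local} and Lemma \ref{lem:spread} show that $(h,s_v)$ is good.
\end{proof}

\subsection{Isometries fixing the polarisation}

\begin{prop}\label{prop:fix}
If $g\in\Or^+(V)$ fixes the positive vector $h$, then $(h,g)$ is good.
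\end{prop}

\begin{proof}
First let $g=s_v$ for a negative $v\in h^\perp$. The space $h^\perp$ has signature $(2,b-3)$, so $v$ lies in a rational negative definite plane $\Pi\subset h^\perp$. Parametrise the lines in $\Pi_\RR$ by their angle in $\RR/\pi\ZZ$, and write $s_\vartheta$ for the reflection associated with the line of angle $\vartheta$. Then
$$s_{\vartheta_3}s_{\vartheta_2}s_{\vartheta_1}=s_{\vartheta_3-\vartheta_2+\vartheta_1}.$$
Let $\vartheta$ be the angle of $v$. By Lemma \ref{lem:open}, (a), the set $\Omega_h\cap\PP(\Pi_\RR)$ is open and dense. So we can choose rational lines $\vartheta_1,\vartheta_2$ such that $\vartheta_1$, $\vartheta_2$, and $\vartheta_3=\vartheta+\vartheta_2-\vartheta_1$ all lie in $\Omega_h$. The line $\vartheta_3$ is rational too, because $s_{\vartheta_3}=s_vs_{\vartheta_1}s_{\vartheta_2}$. The three pairs $(h,s_{\vartheta_i})$ are good and the three reflections fix $h$. Hence $(h,s_v)$ is good.\smallskip

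It remains to write an arbitrary $g$ as a product of reflections in negative vectors of $h^\perp$. By the Cartan--Dieudonn\'e theorem, $g$ is a product of reflections in vectors of $h^\perp$. As $g$ preserves the orientation, an even number of these vectors are positive. Reflections in negative vectors generate a normal subgroup, so it is enough to consider $s_us_{u'}$ with $u,u'\in h^\perp$ positive.\smallskip

Choose a positive rational $w\in h^\perp$ close to a real isotropic vector that is orthogonal to neither $u$ nor $u'$. Then the planes $\langle u,w\rangle$ and $\langle w,u'\rangle$ have signature $(1,1)$. Let $\bar u,\bar w\in\langle u,w\rangle$ be non-zero vectors orthogonal to $u$ and $w$, respectively. They are negative, and on this plane $s_{\bar u}=-s_u$ and $s_{\bar w}=-s_w$. Thus $s_us_w=s_{\bar u}s_{\bar w}$. The same applies to $s_ws_{u'}$, and $s_us_{u'}=(s_us_w)(s_ws_{u'})$.
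\end{proof}

\subsection{Moving the polarisation}

\begin{prop}\label{prop:move}
For all $h,h'\in V$ with $q(h)=q(h')>0$, there is a good pair $(h,g)$ with $g(h)=h'$.
\end{prop}

\begin{proof}
Let $Q\subset V_\RR$ be the affine quadric $q(x)=q(h)$. It is connected, and its rational points are dense. Call two rational points $x,x'\in Q$ equivalent if there is a good pair $(x,g)$ with $g(x)=x'$. This is an equivalence relation, by the groupoid property and since $(x,\id)$ is good by Proposition \ref{prop:fix}.\smallskip

Each equivalence class is $\Gamma$-invariant. Indeed, for $g\in\Gamma$ the realisation of $(x,g)$ at a generic period has the form $(Z,\eta),(Z,g\eta)$. The associated isometry is the identity of $H^2(Z,\QQ)$, which is algebraic because $(x,\id)$ is good.\smallskip

The class of $h$ contains all rational points of the open set
$$U_h=\{x\in Q\mid x\ne h,\ \RR(h-x)\in\Omega_h\},$$
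since $s_{h-x}(h)=x$ and by Lemma \ref{lem:open}, (b). This set is not empty, for it contains $s_v(h)$ whenever $\RR v\in\Omega_h$ and $(v,h)\ne0$. So the class of $h$ contains all rational points of the non-empty $\Gamma$-invariant open set $\Gamma\cdot U_h$, and likewise for $h'$.\smallskip

The group $G={\rm SO}(V_\RR)^0$ is simple with finite centre, and it acts transitively on $Q$ with non-compact stabiliser. By (iii), $\Gamma\cap G$ is a lattice in $G$. According to Moore's theorem \cite[Thm.\ 2.2.6]{Zi}, it therefore acts ergodically on $Q$. Hence $\Gamma\cdot U_h$ and $\Gamma\cdot U_{h'}$ both have full measure. Their intersection is then a non-empty open set, and any rational point in it is equivalent to both $h$ and $h'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
First, every pair $(h,g)$ is good. Indeed, Proposition \ref{prop:move} provides a good pair $(h,g_1)$ with $g_1(h)=g(h)$, and $(h,g_1^{-1}g)$ is good by Proposition \ref{prop:fix}.\smallskip

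Now let $f\colon H^2(Z,\QQ)\cong H^2(Z',\QQ)$ be a Hodge isometry between projective members of the deformation type, and let $a$ be an ample class on $Z$. By Witt's theorem, $\Or(\NS(Z')_\QQ)$ acts transitively on the rational classes of square $q(a)$. These are dense among the real classes of that square, so some of them are ample. Hence, after changing $f$ on $\NS(Z)_\QQ$, which is allowed by Lemma \ref{lem:comp}, we may assume that $f(a)$ is ample.\smallskip

Choose markings with $(Z,\eta),(Z',\eta')\in\MM$, and set $h=\eta(a)$ and $g=\eta'f\eta^{-1}$. By (ii), $g\in\Or^+(V)$ and the period of $(Z,\eta)$ lies in $D_h$. So the two marked manifolds form a realisation of the good pair $(h,g)$. By Lemma \ref{lem:spread}, $f$ is algebraic, and by Lemma \ref{lem:comp} it is induced by a correspondence.\qed

\subsection{Proof of the corollaries}
By Witt's theorem, a Hodge isometry between the transcendental lattices of two projective manifolds of OG10-type extends to a Hodge isometry between their rational second cohomology groups. So Theorem \ref{thm2} applies to it.

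\begin{proof}[Proof of Corollary \ref{cor1}]
The argument is the one used for K3 surfaces by Ram\'on Mar\'i \cite{RM}. The CM field $E$ of Hodge endomorphisms of $T(Z)$ is spanned over $\QQ$ by its elements $e$ with $e\bar e=1$, and these are isometries. Hence all Hodge classes in $H^2(Z,\QQ)^{\otimes2}$ are algebraic.\smallskip

By \cite{Za}, the Hodge group of $T(Z)$ is the unitary group over $E$. Over $\CC$ it becomes a product of general linear groups, and $H^2(Z,\CC)$ is the sum of their standard representations, the duals of these, and trivial representations. By classical invariant theory, the Hodge classes in $H^2(Z,\QQ)^{\otimes k}$ are spanned by products of Hodge classes involving one or two factors. So they are algebraic.\smallskip

Finally, the cup product ${\rm Sym}^2H^2(Z,\QQ)\to H^4(Z,\QQ)$ is injective, and both sides have dimension $300$ by \cite{dCRS}. Restriction to the diagonal of $Z\times Z$ thus proves the last assertion.
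\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
It suffices to find one projective manifold $\widetilde M$ of OG10-type and one Hodge isometry $T(W)\cong T(\widetilde M)$ that is induced by a cycle. Let $\ka=\Db(W)$ if $W$ is a K3 surface, and $\ka=\ka_X$ if $W=F_X$. In both cases, $T(W)$ is identified with the transcendental part of the rational Mukai lattice of $\ka$ by an algebraic Hodge isometry. For $F_X$, this is a rational multiple of the transposed Fano correspondence composed with the square of the Pl\"ucker class.\smallskip

Choose an algebraic Mukai vector $w$ with $w^2=2$, and let $M$ be the moduli space of semistable objects of class $2w$ for a generic stability condition. It has a projective symplectic resolution $\widetilde M$ of OG10-type, and the Mukai homomorphism is a Hodge isometric embedding $w^\perp\hookrightarrow H^2(\widetilde M,\ZZ)$. See \cite{PR} for K3 surfaces, where one can take $w=(1,0,-1)$ and Gieseker stability, and \cite{LPZ,GGO} for cubic fourfolds.\smallskip

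Over the stable locus, the Mukai homomorphism is given by a characteristic class of a quasi-universal family, and so by an algebraic cycle. The closure of this cycle defines a morphism of Hodge structures to $H^2(\widetilde M,\QQ)$. It differs from the Mukai homomorphism by a morphism with values in $\NS(\widetilde M)_\QQ$, which necessarily vanishes on the transcendental part.
\end{proof}

\begin{thebibliography}{dCRS}

\bibitem[AT]{AT} N.\ Addington, R.\ Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math.\ J.\ 163 (2014).

\bibitem[Ar]{Ar} M.\ Artin, \emph{On the solutions of analytic equations}, Invent.\ Math.\ 5 (1968).

\bibitem[Be]{Be} T.\ Beckmann, \emph{Derived categories of hyper-K\"ahler manifolds: extended Mukai vector and integral structure}, Compos.\ Math.\ 159 (2023).

\bibitem[Bl]{Bl} S.\ Bloch, \emph{Semi-regularity and de Rham cohomology}, Invent.\ Math.\ 17 (1972).

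\bibitem[BH]{BH} A.\ Bottini, D.\ Huybrechts, \emph{Derived categories of Fano varieties of lines}, arXiv:2501.03534.

\bibitem[BF]{BF} R.-O.\ Buchweitz, H.\ Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compos.\ Math.\ 137 (2003).

\bibitem[Bu]{Bu} N.\ Buskin, \emph{Every rational Hodge isometry between two K3 surfaces is algebraic}, J.\ Reine Angew.\ Math.\ 755 (2019).

\bibitem[dCRS]{dCRS} M.\ de Cataldo, A.\ Rapagnetta, G.\ Sacc\`a, \emph{The Hodge numbers of O'Grady 10 via Ng\^o strings}, J.\ Math.\ Pures Appl.\ 156 (2021).

\bibitem[GGO]{GGO} F.\ Giovenzana, L.\ Giovenzana, C.\ Onorati, \emph{On the period of Li, Pertusi, and Zhao's symplectic variety}, Canad.\ J.\ Math.\ 76 (2024).

\bibitem[GZ]{GZ} H.\ Guo, R.\ Zhang, \emph{Derived Torelli for Kuznetsov components of cubic fourfolds}, arXiv:2611.01716.

\bibitem[HS]{HS} M.\ Hartlieb, S.\ Shah, \emph{Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations}, arXiv:2608.13403.

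\bibitem[HP]{HP} J.\ Hotchkiss, A.\ Perry, \emph{The period-index conjecture for abelian threefolds and Donaldson--Thomas theory}, arXiv:2405.03315.

\bibitem[Hu1]{HuyInv} D.\ Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent.\ Math.\ 135 (1999); Erratum, 152 (2003).\bibitem[Hu2]{HuyIso} D.\ Huybrechts, \emph{Motives of isogenous K3 surfaces}, Comment.\ Math.\ Helv.\ 94 (2019).

\bibitem[HT]{HT} D.\ Huybrechts, R.\ Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math.\ Ann.\ 346 (2010); Erratum, 358 (2014).

\bibitem[KK]{KK} G.\ Kapustka, M.\ Kapustka, \emph{Constructions of derived equivalent hyper-K\"ahler fourfolds}, arXiv:2312.14543.

\bibitem[KS]{KS} K.\ Kemboi, E.\ Segal, \emph{The Fano of lines, the Kuznetsov component, and a flop}, arXiv:2506.20559.

\bibitem[KM]{KM} A.\ Kuznetsov, D.\ Markushevich, \emph{Symplectic structures on moduli spaces of sheaves via the Atiyah class}, J.\ Geom.\ Phys.\ 59 (2009).

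\bibitem[LPZ]{LPZ} C.\ Li, L.\ Pertusi, X.\ Zhao, \emph{Elliptic quintics on cubic fourfolds, O'Grady 10, and Lagrangian fibrations}, Adv.\ Math.\ 408 (2022).

\bibitem[Li]{Li} M.\ Lieblich, \emph{Moduli of complexes on a proper morphism}, J.\ Algebraic Geom.\ 15 (2006).

\bibitem[LO]{LO} M.\ Lieblich, M.\ Olsson, \emph{Fourier--Mukai partners of K3 surfaces in positive characteristic}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 48 (2015).

\bibitem[Ma1]{MaSur} E.\ Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in: Complex and differential geometry, Springer Proc.\ Math.\ 8 (2011).

\bibitem[Ma2]{MaIso} E.\ Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic}, Compos.\ Math.\ 160 (2024).

\bibitem[MSY]{MSY} D.\ Maulik, J.\ Shen, Q.\ Yin, \emph{On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.

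\bibitem[PR]{PR} A.\ Perego, A.\ Rapagnetta, \emph{Deformation of the O'Grady moduli spaces}, J.\ Reine Angew.\ Math.\ 678 (2013).

\bibitem[RM]{RM} J.\ Ram\'on Mar\'i, \emph{On the Hodge conjecture for products of certain surfaces}, Collect.\ Math.\ 59 (2008).

\bibitem[Ta]{Ta} L.\ Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom.\ Topol.\ 27 (2023).

\bibitem[To]{To} Y.\ Toda, \emph{Deformations and Fourier--Mukai transforms}, J.\ Differential Geom.\ 81 (2009).

\bibitem[Va]{Va} M.\ Varesco, \emph{Hodge similarities, algebraic classes, and Kuga--Satake varieties}, Math.\ Z.\ 305 (2023).

\bibitem[Ve1]{VeTor} M.\ Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math.\ J.\ 162 (2013); Errata, 169 (2020).

\bibitem[Ve2]{VeErg} M.\ Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math.\ 215 (2015).

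\bibitem[Za]{Za} Yu.\ Zarhin, \emph{Hodge groups of K3 surfaces}, J.\ Reine Angew.\ Math.\ 341 (1983).

\bibitem[Zi]{Zi} R.\ Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser (1984).

\end{thebibliography}

\end{document}
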